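\documentclass[11pt,reqno]{amsart}

\usepackage{a4wide}
\usepackage{dsfont}
\usepackage{amssymb,amsmath}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}[proposition]{Question}

\newcommand{\cst}{\ensuremath{\mathrm{C}^*}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\tens}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\I}{\mathds{1}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

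\DeclareMathOperator{\C}{C}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}

\title[Quantum families and a normal subgroup theorem]{Finite quantum families of invertible maps and a normal subgroup theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Hopf image, quantum automorphism group, normal subgroup theorem, commuting square}
\subjclass[2020]{Primary 46L67, Secondary 46L37, 16T05}

\begin{document}

\begin{abstract}
A finite quantum family of invertible maps can be read in two directions, and so has two Hopf images. An analogue of the normal subgroup theorem of Margulis, Burger--Mozes and Bader--Shalom is proved for their double crossed product. In particular, the quantum group preserving two complementary subalgebras, of dimension at least five, of a finite dimensional \cst-algebra has only finite proper quantum subgroups if and only if both associated families generate Wang's quantum automorphism groups. The proof is an entropy argument which uses neither property (T) nor boundaries. It is applied to construct continuum many finitely presented compact quantum groups of Kac type which have the fusion rules of $SO(3)\times SO(3)$, but no non-trivial proper closed quantum subgroups. Each of them is generated by every non-trivial quantum family that it contains, and by no finite one.
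\end{abstract}

\maketitle

\section{Introduction}

A compact Lie group is studied through its closed subgroups, above all its tori, and the same strategy has worked for the best known compact quantum groups. The free unitary, orthogonal and permutation quantum groups contain many classical groups and duals of discrete groups. The fact that they are generated by smaller quantum groups is the source of such properties as residual finite dimensionality and Connes embeddability (\cite{BCV,Ch,BCF}). The notion behind these results is the \emph{Hopf image} of Banica and Bichon (\cite{BB}). Skalski and So{\l}tan gave it a geometric form in \cite{SS}: every state-preserving quantum family of invertible maps of a finite quantum space generates a compact quantum group, and finite generating families correspond to finite dimensional inner faithful $*$-representations. One would like to know which quantum groups are generated in this way. More broadly, one may ask whether a compact quantum group with the fusion rules of a Lie group has to be built from smaller ones, as the maximal torus conjectures of \cite{BP} would suggest.

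In this article we show that Hopf images govern a rigidity phenomenon, which answers the second question in the negative. Let $\sM_1,\sM_2$ be orthogonal subalgebras of a finite dimensional \cst-algebra $\sM=\sM_1\sM_2$, both of dimension at least five. Each of them carries a finite quantum family of invertible maps determined by the other. Let $\GG$ be the quantum group of trace-preserving symmetries of $\sM$ which leave both subalgebras invariant. We prove that \emph{every proper closed quantum subgroup of $\GG$ is finite if and only if the two families generate Wang's quantum automorphism groups of $\sM_1$ and $\sM_2$} (Corollary \ref{pairs}). This follows from a normal subgroup theorem for double crossed products (Theorems \ref{general} and \ref{NST}). We then construct pairs which satisfy this condition and have no finite quantum symmetry at all. The outcome is \emph{a continuum of finitely presented compact quantum groups of Kac type, with the fusion rules of $SO(3)\times SO(3)$, whose only closed quantum subgroups are the trivial one and the whole quantum group, and whose function algebras have no finite dimensional $*$-representations except multiples of the counit} (Theorem \ref{main}). The examples are generic, and we do not exhibit an explicit one.

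The model for these results is the theorem of Margulis (\cite{Ma}) on normal subgroups of higher rank lattices, its extension to lattices in products by Burger and Mozes (\cite{BM}) and by Bader and Shalom (\cite{BS}), and the finitely presented simple groups of \cite{BM}. Inner faithfulness takes the place of density of the projections of the lattice. The classical proofs show separately that a quotient has property (T) and that it is amenable. We use instead a single cocycle, the logarithmic gradient of the distribution of a random walk, and show that it splits along the two factors. The idea of such a splitting is Shalom's (\cite{Sh}). The use of entropy goes back to \cite{KV} and, for fusion algebras, to \cite{HI}, and cocycles are extracted from random walks in \cite{EK,Oz}. Orthogonal pairs of subalgebras were introduced by Popa (\cite{Po}), and their Hopf images by Banica (\cite{Ba1,Ba3}). Quantum symmetry groups closely related to $\GG$ were attached to Hadamard matrices in \cite{Gr,BGHP}, where it is observed that the representation category does not depend on the matrix.

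The article is arranged as follows. Section 2 recalls quantum families, Hopf images and the known results that we use. Section 3 introduces pairings and their doubles, and Section 4 contains the normal subgroup theorem. In Section 5 we construct pairs of subalgebras for which both families are generating, and in Section 6 we remove their finite symmetries. Section 7 discusses Hadamard matrices and some questions, and the Appendix shows that the quantum group remembers the pair.

\section{Quantum families of invertible maps and Hopf images}

We refer to \cite{NT} for compact quantum groups. The algebra $\C(\GG)$ is always the universal completion of the Hopf $*$-algebra $\Pol(\GG)$, and closed quantum subgroups correspond to Hopf $*$-algebra quotients of $\Pol(\GG)$. All quantum groups below are of Kac type. A representation $V\in\B(H_V)\tens\C(\GG)$ is unitary and of finite dimension $d_V$, and $V\tens W=V_{13}W_{23}$. A set of representations \emph{generates} $\Rep\GG$ if every representation is obtained from it by taking conjugates, tensor products, direct sums and subrepresentations. By Tannaka--Krein duality, a closed quantum subgroup which has the same invariant vectors as $\GG$ in all representations is equal to $\GG$.

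The symbol $\tr$ denotes the normalized trace on a matrix algebra, and $\Sigma$ denotes a flip. For quantum groups of Kac type, the partial trace of an intertwiner over its first or last leg is again an intertwiner, and
\begin{equation}\label{Kac}
(\tr\tens\id)\bigl(V^*(x\tens\I)V\bigr)=\tr(x)\I,\qquad x\in\B(H_V).
\end{equation}

A finite dimensional \cst-algebra $\sM$ is always equipped with its \emph{canonical trace} $\tau$, the normalized trace of the left regular representation. Let $\sB$ be a unital \cst-algebra. A unital $*$-homomorphism $\beta\colon\sM\to\sM\tens\sB$ has a matrix $(u_{ij})$, given by $\beta(x_j)=\sum_ix_i\tens u_{ij}$ for an orthonormal basis $(x_i)$ of $L^2(\sM,\tau)$. We always take the $x_i$ self-adjoint, so that the $u_{ij}$ are self-adjoint too.

\begin{definition}
We call $\beta$ a \emph{quantum family} on $\sM$ if its matrix is unitary. The family is \emph{finite} if $\dim\sB<\infty$, and \emph{trivial} if $\beta(x)=x\tens\I$ for all $x\in\sM$.
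\end{definition}

By \cite[Proposition 3.3]{SS} these are exactly the $\tau$-preserving quantum families of invertible maps. By \cite[Theorem 3.4]{SS} they correspond to unital $*$-homomorphisms from $\C(\Aut(\sM,\tau))$ to $\sB$, where $\Aut(\sM,\tau)$ is Wang's quantum automorphism group (\cite{Wa1}).

Let $\Lambda\colon\C(\GG)\to\sB$ be a unital $*$-homomorphism. Its \emph{Hopf image} is the smallest closed quantum subgroup through which $\Lambda$ factorizes. It is obtained by dividing by the common kernel of the maps $\Lambda^{\tens n}\circ\Delta^{(n-1)}$ (\cite[Theorem 4.1]{SS}). If the Hopf image is $\GG$, we say that $\Lambda$ is \emph{inner faithful}, or that the corresponding family \emph{generates} $\GG$. Write $V^\Lambda=(\id\tens\Lambda)(V)$, and call $\xi\in H_V$ \emph{$\Lambda$-fixed} if $V^\Lambda(\xi\tens\I)=\xi\tens\I$. The following criterion is well known (cf.~\cite{BB}).

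\begin{proposition}\label{criterion}
The map $\Lambda$ is inner faithful if and only if every $\Lambda$-fixed vector is $\GG$-invariant. In this case, if $V$ is irreducible and $T\tens\I$ commutes with $V^\Lambda$, then $T$ is a scalar.
\end{proposition}

\begin{proof}
The image of $V$ under $\Lambda^{\tens n}\circ\Delta^{(n-1)}$ is $V^\Lambda_{12}\cdots V^\Lambda_{1,n+1}$. So if $\Lambda$ is inner faithful, fixing $\xi$ and commuting with $T$ both pass from $V^\Lambda$ to $V$. Conversely, vectors invariant under the Hopf image are $\Lambda$-fixed. If they are all $\GG$-invariant, the Hopf image is $\GG$.
\end{proof}

We will use three results from the literature. Here $U_n^+$ is the free unitary quantum group, with fundamental representation $u$.

\begin{theorem}\label{known}
\noindent
\begin{enumerate}
\item\label{kB} \textup{(\cite{Ba2})} If $\dim\sM\geq5$, then $\Aut(\sM,\tau)$ is of Kac type, is not coamenable, and has the fusion rules of $SO(3)$, with $L^2(\sM)\ominus\CC\I$ of spin one. For $\sM=M_n(\CC)$ the action $a\mapsto u(a\tens\I)u^*$ identifies $\Pol(\Aut(\sM,\tau))$ with a Hopf $*$-subalgebra of $\Pol(U_n^+)$.
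\item\label{kC} \textup{(\cite{Ch})} The quantum group $U_2^+$ is generated by $U(2)$ and the diagonally embedded dual of the free group $\mathbb{F}_2$. For $n\geq3$, $U_n^+$ is generated by $U(n)$ and $U_{n-1}^+$.
\item\label{kL} \textup{(\cite[Theorem 5.31]{LR}, cf.~\cite[Section 2.7]{NT})} If $\Rep\GG$ admits a unitary braiding, then it is amenable, and hence $\GG$ is coamenable.
\end{enumerate}
\end{theorem}

\section{Pairings and their doubles}

In this section we introduce the quantum groups to which the normal subgroup theorem applies. Let $\GG_1$ and $\GG_2$ be compact quantum groups of Kac type, with self-conjugate generating representations $X$ and $Y$ respectively.

\begin{definition}
A \emph{pairing} is a unitary $\sigma\colon H_X\tens H_Y\to H_Y\tens H_X$ such that
\[
\Sigma\sigma=X^{\Lambda_1},\qquad\Sigma\sigma^*=Y^{\Lambda_2}
\]
for some unital $*$-homomorphisms $\Lambda_1\colon\C(\GG_1)\to\B(H_Y)$ and $\Lambda_2\colon\C(\GG_2)\to\B(H_X)$. It is \emph{non-degenerate} if both $\Lambda_1$ and $\Lambda_2$ are inner faithful.
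\end{definition}

Given a pairing, use $\sigma$ to move $a$ copies of $H_X$ across $b$ copies of $H_Y$. This defines a unitary $\sigma_{a,b}$, which is a product of $b$ copies of $\sigma_{a,1}$, and also of $a$ copies of $\sigma_{1,b}$. We have $\Sigma\sigma_{a,1}=(X^{\tens a})^{\Lambda_1}$ and $\Sigma\sigma_{1,b}^*=(Y^{\tens b})^{\Lambda_2}$, so $\sigma_{a,b}$ is natural with respect to the intertwiners of both quantum groups. It therefore extends to unitaries
\[
\sigma_{V,W}\colon H_V\tens H_W\longrightarrow H_W\tens H_V,\qquad V\in\Rep\GG_1,\ W\in\Rep\GG_2,
\]
natural in $V$ and $W$, such that $\Sigma\sigma_{V,Y}=V^{\Lambda_1}$, $\Sigma\sigma_{X,W}^*=W^{\Lambda_2}$ and
\begin{equation}\label{hex}
\sigma_{V\tens V',W}=(\sigma_{V,W}\tens\I)(\I\tens\sigma_{V',W}),\qquad
\sigma_{V,W\tens W'}=(\I\tens\sigma_{V,W'})(\sigma_{V,W}\tens\I).
\end{equation}
By \eqref{hex}, the assignment $V\boxtimes W\mapsto H_V\tens H_W$, with the tensor structure $\I\tens\sigma_{V',W}^*\tens\I$, is a unitary fibre functor on $\Rep(\GG_1\times\GG_2)$.

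\begin{definition}
The compact quantum group given by this functor through Tannaka--Krein duality is the \emph{double} $\GG_1\bowtie\GG_2$.
\end{definition}

This is the usual double crossed product (\cite{DT,BV}). By construction, $\Rep\GG_1$ and $\Rep\GG_2$ are full subcategories of its representation category, and each $\sigma_{V,W}$ is an intertwiner. Its irreducible representations are the products $V\tens W$ of irreducible ones, and these are pairwise inequivalent. All intertwiners between words in $X$ and $Y$ are generated by $\sigma$ and by the intertwiners of $\GG_1$ and $\GG_2$. Hence $\C(\GG_1\bowtie\GG_2)$ is the universal \cst-algebra generated by $\C(\GG_1)$ and $\C(\GG_2)$ subject to
\begin{equation}\label{rel}
(\sigma\tens\I)X_{13}Y_{23}=Y_{13}X_{23}(\sigma\tens\I).
\end{equation}
In particular the double is of Kac type.

Our main examples are quantum subgroups of Wang's quantum groups.

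\begin{definition}
Unital $*$-subalgebras $\sM_1,\sM_2\subset\sM$ are \emph{complementary} if $\dim\sM=\dim\sM_1\dim\sM_2$ and $\tau(ab)=\tau(a)\tau(b)$ for all $a\in\sM_1$, $b\in\sM_2$. A quantum family $\beta\colon\sM\to\sM\tens\sB$ \emph{preserves the pair} if $\beta(\sM_i)\subset\sM_i\tens\sB$ for $i=1,2$.
\end{definition}

For such a pair the multiplication maps
\[
\mu_{12}\colon L^2(\sM_1)\tens L^2(\sM_2)\to L^2(\sM),\qquad\mu_{21}\colon L^2(\sM_2)\tens L^2(\sM_1)\to L^2(\sM)
\]
are unitary. Thus $\sM$ is a free module over each $\sM_i$, and $\tau$ restricts to the canonical trace of $\sM_i$. Put $\sigma=\mu_{21}^*\mu_{12}$. Left multiplication by $\sM_1$ on $L^2(\sM)\cong L^2(\sM_2)\tens L^2(\sM_1)$ commutes with right multiplication by $\sM_1$. It therefore defines a unital $*$-homomorphism $\beta_1\colon\sM_1\to\sM_1\tens\B(L^2(\sM_2))$. In a basis $(a_i)$, its matrix is determined by
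\begin{equation}\label{beta}
a_jb=\sum_i(u_{ij}b)\,a_i,\qquad b\in\sM_2.
\end{equation}
This matrix is $\Sigma\sigma$, so $\beta_1$ is a finite quantum family. In the same way we get a finite quantum family $\beta_2$ on $\sM_2$, with matrix $\Sigma\sigma^*$. Thus $\sigma$ is a pairing between $\Aut(\sM_1,\tau)$ and $\Aut(\sM_2,\tau)$. We denote its double by $\Aut(\sM;\sM_1,\sM_2)$.

\begin{proposition}\label{universal}
Let $\sM_1,\sM_2\subset\sM$ be complementary.
\begin{enumerate}
\item\label{u1} A quantum family preserving the pair restricts to quantum families on $\sM_1$ and $\sM_2$, and maps $\sM_i^\perp$ into $\sM_i^\perp\tens\sB$.
\item\label{u2} The quantum group $\GG=\Aut(\sM;\sM_1,\sM_2)$ has an action $\alpha$ on $\sM$ such that $\Lambda\mapsto(\id\tens\Lambda)\circ\alpha$ is a bijection from the unital $*$-homomorphisms $\C(\GG)\to\sB$ to the quantum families preserving the pair.
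\end{enumerate}
\end{proposition}

\begin{proof}
Ad \eqref{u1}. With respect to $\sM_i\oplus\sM_i^\perp$ the matrix of the family is $\left[\begin{smallmatrix}u&x\\0&y\end{smallmatrix}\right]$, with self-adjoint entries. Sum the diagonal entries in $u^*u=\I$ and in $uu^*+xx^*=\I$. Comparing the results gives $\sum x_{kl}^2=0$. So $x=0$ and $u$ is unitary.

Ad \eqref{u2}. Let $\alpha_i$ be the action on $\sM_i$, and put $\alpha(ab)=\alpha_1(a)\alpha_2(b)$ for $a\in\sM_1$, $b\in\sM_2$. The matrix of $\alpha$ is the unitary representation $X\tens Y$. Relation \eqref{rel} says precisely that $\alpha(ba)=\alpha_2(b)\alpha_1(a)$. Hence $\alpha$ preserves the involution, and it is a left module map over both $\sM_1$ and $\sM_2$, so it is multiplicative. Conversely, the two restrictions of a family preserving the pair satisfy \eqref{rel}, by multiplicativity.
\end{proof}

\begin{remark}
Every inner faithful $\Lambda_1\colon\C(\GG_1)\to\B(H)$ with $\dim H<\infty$ leads to a non-degenerate pairing. After adding its contragredient we may assume that $\Lambda_1$ is self-conjugate. Then $\Sigma(X^{\Lambda_1})^*\Sigma$ defines a representation of $\C(U^+_{\dim H})$ on $H_X$, and one takes its Hopf image for $\GG_2$ (cf.~\cite{Ba1}).
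\end{remark}

\section{Quantum subgroups of doubles}

In this section $\sigma$ is a non-degenerate pairing and $\KK$ is a closed quantum subgroup of $\GG=\GG_1\bowtie\GG_2$. Representations of $\GG_1$ and $\GG_2$ are also viewed as representations of $\KK$. We first study a random walk on the countable set $I$ of classes of irreducible representations of $\KK$.

For a function $f$ on $I$ and $S\in\Rep\KK$, let $f(S)\in\B(H_S)$ act as $f(s)$ on the $s$-isotypic component. Then $Tf(S)=f(S')T$ for all $T\in\Mor_\KK(S,S')$. Put
\[
\la f\ra=\sum_{s\in I}d_s^2f(s),\qquad
(P_Sf)(s)=\tr f(S\tens s)=\sum_{t\in I}\dim\Mor_\KK(t,S\tens s)\,\frac{d_t}{d_Sd_s}\,f(t),
\]
and $\|f\|_1=\la|f|\ra$. Each $P_S$ is a Markov operator and $P_{S\tens S'}=P_{S'}P_S$. Frobenius reciprocity gives $\la g\,P_Sf\ra=\la f\,P_{\bar S}\,g\ra$. Since $X$ and $Y$ are self-conjugate and $X\tens Y\cong Y\tens X$, the operators
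\[
P=P_X,\qquad Q=P_Y
\]
are symmetric and commute.

Let $0<\eps\leq\frac12$ and $r=1-\eps$, and let $\delta$ be the indicator function of the trivial representation. Define
\[
w_a=\eps^3\binom{a+2}{2}r^a,\qquad R_\eps=\sum_{a,b\geq0}w_aw_bP^aQ^b,\qquad m=m_\eps=R_\eps\delta.
\]
Then $\sum w_a=1$, $\sum aw_a\leq3/\eps$ and $\la m\ra=1$. Every $s\in I$ occurs in some $X^{\tens a}\tens Y^{\tens b}$, so $m>0$. We put $\ell=\log m$. The letter $C$ will denote constants which may depend on the representations involved, but not on $\eps$ or on the variable $s\in I$.

\begin{proposition}\label{density}
\noindent
\begin{enumerate}
\item\label{d1} For each $S\in\Rep\KK$ we have $P_Sm\leq Cm$, and $|\ell(t)-\ell(s)|\leq C$ whenever $t\subset S\tens s$. Moreover $\la m|\ell|\ra<\infty$.
\item\label{d2} We have $\la(m-Pm)^2/m\ra\leq4\eps^2$ and $\|m-Pm\|_1\leq2\eps$. The same holds for $Q$.
\end{enumerate}
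\end{proposition}

\begin{proof}
Ad \eqref{d1}. With $w_{-1}=0$ we have $w_{a-1}/w_a=a/((a+2)r)\leq2$. Thus $Pm\leq2m$ and $Qm\leq2m$. Since $S$ is contained in a finite sum of representations $X^{\tens a}\tens Y^{\tens b}$, we get $P_Sm\leq Cm$. If $t\subset S\tens s$, then $s\subset\bar S\tens t$, so $d_s\leq d_Sd_t$ and
\[
m(t)\leq d_S^2\,(P_Sm)(s)\leq Cm(s).
\]
The opposite inequality follows by using $\bar S$. In particular $|\ell|$ grows at most linearly in $a+b$ on the constituents of $X^{\tens a}\tens Y^{\tens b}$, which gives the last claim.

Ad \eqref{d2}. Put $\theta_a=1-w_{a-1}/w_a=r^{-1}\bigl(\frac2{a+2}-\eps\bigr)$, so that $m-Pm=\sum\theta_aw_aw_bP^aQ^b\delta$. The Cauchy--Schwarz inequality, applied at each point of $I$, gives $\la(m-Pm)^2/m\ra\leq\sum w_a\theta_a^2$. Now
\[
\sum_aw_a\frac2{a+2}=\eps^3\sum_a(a+1)r^a=\eps,\qquad
\sum_aw_a\frac4{(a+2)^2}\leq2\eps^3\sum_ar^a=2\eps^2.
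\]
Hence $\sum w_a\theta_a^2\leq\eps^2/r^2\leq4\eps^2$. The second estimate follows by Cauchy--Schwarz.
\end{proof}

A family $T=(T(s))_{s\in I}$ with $T(s)\in\B(H\tens H_s)$ defines operators $T(S)$ for all $S\in\Rep\KK$, by decomposing $S$ into irreducibles. We put
\[
\|T\|_m^2=\sum_{s\in I}d_s^2\,m(s)\tr\bigl(T(s)^*T(s)\bigr).
\]
With $g(s)=\tr(T(s)^*T(s))$, Proposition \ref{density}\eqref{d1} gives
\begin{equation}\label{shift}
\|T(S\tens\,\cdot\,)\|_m^2=\la m\,P_Sg\ra=\la g\,P_{\bar S}m\ra\leq C\|T\|_m^2.
\end{equation}
For $V,S\in\Rep\KK$ define
\[
c_V(S)=\ell(V\tens S)-\I\tens\ell(S),\qquad\cE=\cE_\eps=\|c_X\|_m^2+\|c_Y\|_m^2.
\]
The operator $c_V(S)$ is a self-adjoint intertwiner, natural in $V$ and $S$. Its norm is bounded independently of $S$ and $\eps$. It satisfies the cocycle identity
\begin{equation}\label{cocycle}
c_{V\tens V'}(S)=c_V(V'\tens S)+\I\tens c_{V'}(S).
\end{equation}
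By \eqref{shift} and \eqref{cocycle}, we have $\|c_V\|_m^2\leq C\cE$ for every $V\in\Rep\KK$.

The next result will make errors of size $\eps$ negligible in comparison with the cocycle.

\begin{proposition}\label{energy}
If $\KK$ is infinite, then $\limsup_{\eps\to0}\cE_\eps/\eps^2=\infty$.
\end{proposition}

\begin{proof}
Suppose that $\cE_\eps\leq C\eps^2$ for all small $\eps$, and let $f=\sqrt{m_\eps}$. For $T$ equal to $P$, $Q$ or $R_\eta$, write $\la g\,Tg'\ra=\sum_{s,t}\kappa_T(s,t)g(s)g'(t)$. The kernel $\kappa_T$ is symmetric and non-negative, with row sums $d_s^2$. Put
\[
\cD(T)=\sum_{s,t}\kappa_T(s,t)\bigl(f(s)-f(t)\bigr)^2=2\la f(f-Tf)\ra.
\]
Then $\cD(P)=\|e^{c_X/2}-\I\|_m^2\leq C\eps^2$, and likewise for $Q$. For $x,y\in[-1,1]$ we have $1-x^ay^b\leq a(1-x)+b(1-y)$. The spectral theorem for the commuting self-adjoint contractions $P$ and $Q$ therefore gives $\cD(R_\eta)\leq C\eps^2/\eta$. With $\eta=\eps^{3/2}$ we obtain
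\[
\|m_\eps-R_\eta m_\eps\|_1\leq\sum_{s,t}\kappa_{R_\eta}(s,t)\,|f(s)^2-f(t)^2|\leq2\cD(R_\eta)^{1/2}\leq C\eps^{1/4}.
\]
On the other hand $R_\eta m_\eps=R_\eps m_\eta$, and by Proposition \ref{density}\eqref{d2}
\[
\|m_\eta-R_\eps m_\eta\|_1\leq\frac3\eps\bigl(\|m_\eta-Pm_\eta\|_1+\|m_\eta-Qm_\eta\|_1\bigr)\leq12\eps^{1/2}.
\]
Hence $\|m_\eps-m_{\eps^{3/2}}\|_1\leq C\eps^{1/4}$. Along a sequence with $\eps_{j+1}=\eps_j^{3/2}$, the functions $m_{\eps_j}$ thus converge in $\|\cdot\|_1$ to some $m_\infty\geq0$ with $\la m_\infty\ra=1$ and $Pm_\infty=Qm_\infty=m_\infty$. This function attains its maximum, and so it is constant by the maximum principle. Therefore $I$ is finite.
\end{proof}

We now show that the cocycle of a representation of $\GG_1$ hardly changes when $Y$ is moved across it. For $V\in\Rep\GG_1$, define an operator on $H_V\tens H_Y\tens H_S$ by
\[
D_V(S)=c_V(Y\tens S)-(\sigma_{V,Y}^*\tens\I)\bigl(\I\tens c_V(S)\bigr)(\sigma_{V,Y}\tens\I).
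\]

\begin{proposition}\label{flat}
For every $V\in\Rep\GG_1$ we have $\|D_V\|_m^2\leq C\bigl(\eps^2+\eps\sqrt{\cE}\bigr)$.
\end{proposition}

\begin{proof}
We begin with $V=X$. Fix $s\in I$, and consider the following positive invertible intertwiners of $X\tens Y\tens s$:
\[
A=(\sigma^*\tens\I)\bigl(\I\tens m(X\tens s)\bigr)(\sigma\tens\I),\qquad B=\I\tens m(Y\tens s),\qquad Z=m(X\tens Y\tens s).
\]
The operator $Z$ commutes with $A$ and $B$, and
\[
D:=D_X(s)=\log Z-\log A-\log B+\ell(s)\I.
\]
We use the Golden--Thompson inequality as in \cite{CL}:
\[
\tr\bigl(Ze^{-D}\bigr)=\frac{\tr\bigl(e^{\log A+\log B}\bigr)}{m(s)}\leq\frac{\tr(AB)}{m(s)}.
\]
Since $\Sigma\sigma=X^{\Lambda_1}$, formula \eqref{Kac} shows that the partial trace of $A$ over $H_X$ is $\I\tens(\tr\tens\id)m(X\tens s)$. This equals $(Pm)(s)\I$, because $s$ is irreducible. Thus $\tr(AB)=(Pm)(s)(Qm)(s)$, and by Proposition \ref{density}\eqref{d2}
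\begin{equation}\label{GT}
\sum_sd_s^2\tr\bigl(Ze^{-D}\bigr)\leq\Bigl\la\frac{Pm\cdot Qm}{m}\Bigr\ra=1+\Bigl\la\frac{(m-Pm)(m-Qm)}{m}\Bigr\ra\leq1+4\eps^2.
\end{equation}

Next, as functions of $s$,
\[
\tr Z=PQm,\quad\tr(Z\log Z)=PQ(m\ell),\quad\tr(Z\log A)=P(\ell\,Qm),\quad\tr(Z\log B)=Q(\ell\,Pm).
\]
The last identity is obtained by decomposing $Y\tens s$ into irreducibles. The one before it is obtained by conjugating with $\sigma$ and decomposing $X\tens s$. All sums below converge absolutely by Proposition \ref{density}\eqref{d1}, so
\begin{equation}\label{mixed}
\sum_sd_s^2\tr(ZD)=\la\ell\,(1-P)(1-Q)m\ra=\la(m-Pm)(\ell-Q\ell)\ra\leq2\eps\sqrt{\cE}.
\end{equation}
In the last step we used $(Q\ell-\ell)(s)=\tr c_Y(s)$ and the Cauchy--Schwarz inequality. Since $\sum_sd_s^2\tr Z=1$, adding \eqref{GT} and \eqref{mixed} gives
\[
\sum_sd_s^2\tr\bigl(Z(e^{-D}-\I+D)\bigr)\leq4\eps^2+2\eps\sqrt{\cE}.
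\]
By Proposition \ref{density}\eqref{d1} we have $m(s)\I\leq CZ$ and $\|D\|\leq C$. The second bound implies $D^2\leq C(e^{-D}-\I+D)$. This proves the statement for $V=X$.

Recall that $\sigma_{V',Y}$ is an intertwiner. Together with \eqref{hex} and \eqref{cocycle}, this gives
\[
D_{V\tens V'}(S)=(\I\tens\sigma_{V',Y}^*\tens\I)\,D_V(V'\tens S)\,(\I\tens\sigma_{V',Y}\tens\I)+\I\tens D_{V'}(S).
\]
By \eqref{shift} the estimate passes to tensor powers of $X$. By naturality it passes to direct sums and to $\GG_1$-subrepresentations.
\end{proof}

We can now prove the general form of the normal subgroup theorem.

\begin{theorem}\label{general}
Let $\KK$ be a closed quantum subgroup of the double of a non-degenerate pairing. Let $\cS$ consist of those irreducible representations of $\GG_1$ and of $\GG_2$ which have a non-zero $\KK$-invariant vector. If the restrictions of the members of $\cS$ generate $\Rep\KK$, then $\KK$ is finite.
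\end{theorem}

\begin{proof}
Suppose that $\KK$ is infinite. By Proposition \ref{energy} we can let $\eps\to0$ along a sequence for which $\eps^2/\cE\to0$. After passing to a subsequence, the finite limits
\[
\psi(t)=\lim\|c_t\|_m^2/\cE,\qquad t\in I,
\]
exist. Clearly $\psi$ vanishes on the trivial representation.

For $V\in\Rep\KK$ put $\gamma_V(s)=(\id\tens\tr)\bigl(c_V(s)^2\bigr)\in\B(H_V)$. This is an intertwiner, natural in $V$, and a scalar if $V$ is irreducible for $\KK$. Hence
\begin{equation}\label{psi}
\psi(V)=\lim\la m\gamma_V\ra/\cE,\qquad\tr\psi(V)=\lim\|c_V\|_m^2/\cE.
\end{equation}

Let now $V$ be an irreducible representation of $\GG_1$. We claim that $\psi(V)$ is a scalar. Put $U=V^{\Lambda_1}$, and let $\Phi(x)=(\id\tens\tr)\bigl(U^*(x\tens\I)U\bigr)$ for $x\in\B(H_V)$. The two terms in the definition of $D_V$ have $\|\cdot\|_m$-norm $O(\sqrt{\cE})$. By Proposition \ref{flat}, their difference has norm $o(\sqrt{\cE})$. The partial traces of their squares over $H_Y\tens H_s$ are $(Q\gamma_V)(s)$ and $\Phi(\gamma_V(s))$ respectively. So by the Cauchy--Schwarz inequality
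\[
\la m\,Q\gamma_V\ra-\Phi\bigl(\la m\gamma_V\ra\bigr)=o(\cE).
\]
Moreover $\la m\,Q\gamma_V\ra-\la m\gamma_V\ra=\la(Qm-m)\gamma_V\ra$. As $0\leq\gamma_V\leq C\I$, Proposition \ref{density}\eqref{d2} bounds the normalized trace norm of this operator by
\[
2\eps\la m(\tr\gamma_V)^2\ra^{1/2}\leq C\eps\sqrt{\cE}=o(\cE).
\]
By \eqref{psi} we get $\Phi(\psi(V))=\psi(V)$. Thus the orthogonal projection of $U^*(\psi(V)\tens\I)U$ onto $\B(H_V)\tens\I$ is $\psi(V)\tens\I$, which has the same Hilbert--Schmidt norm. It follows that $\psi(V)\tens\I$ commutes with $U$, and Proposition \ref{criterion} proves the claim.

The definitions of $m$, $\cE$ and $\psi$ are symmetric in $\GG_1$ and $\GG_2$. So $\psi(W)$ is also a scalar for every irreducible representation $W$ of $\GG_2$.

If $V\in\cS$, the scalar operator $\psi(V)$ vanishes on a non-zero vector, so $\psi(V)=0$. This means that $\|c_V\|_m^2=o(\cE)$. By \eqref{shift} and \eqref{cocycle}, this property passes to tensor products, and it clearly passes to direct sums and $\KK$-subrepresentations. The set $\cS$ is closed under conjugation and generates $\Rep\KK$. Therefore $\cE=\|c_X\|_m^2+\|c_Y\|_m^2=o(\cE)$, a contradiction.
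\end{proof}

\begin{theorem}\label{NST}
Assume that $\GG_1$ and $\GG_2$ are not coamenable, and that each non-trivial irreducible representation of $\GG_i$ generates $\Rep\GG_i$, for $i=1,2$. Then for any non-degenerate pairing, every proper closed quantum subgroup of $\GG=\GG_1\bowtie\GG_2$ is finite.
\end{theorem}

\begin{proof}
Let $\KK$ be an infinite closed quantum subgroup. Let $\cR_i\subset\Rep\KK$ be the full subcategory generated by the restrictions of the representations of $\GG_i$. Call the index $i$ \emph{full} if no non-trivial irreducible representation of $\GG_i$ has a non-zero $\KK$-invariant vector. By Frobenius reciprocity, restriction $\Rep\GG_i\to\cR_i$ is then an equivalence. By Theorem \ref{general} at least one index is full, say $i=1$.

Let $p$ be the indicator function of the set of irreducible objects of $\cR_1$. It suffices to show that $p(W)=0$ for every non-trivial irreducible representation $W$ of $\GG_2$. Indeed, then $\Mor_\KK(\bar V,W)=0$ for all $V\in\Rep\GG_1$. So no non-trivial irreducible representation of $\GG$ has a non-zero $\KK$-invariant vector, and $\KK=\GG$.

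Suppose that $p(W)\neq0$ for such a $W$. Frobenius reciprocity gives $p(X\tens W)=\I\tens p(W)$ and $p(W\tens X)=p(W)\tens\I$. Since $\sigma_{X,W}$ is an intertwiner, $p(W)\tens\I$ commutes with $W^{\Lambda_2}$. By Proposition \ref{criterion} we get $p(W)=\I$. As $W$ generates $\Rep\GG_2$, it follows that
\[
\cR_2\subset\cR_1=\Rep\KK\simeq\Rep\GG_1.
\]
By the assumption on $\GG_1$, the subcategory $\cR_2$ is either trivial or equal to $\Rep\KK$.

In the first case $\KK$ acts trivially on $H_Y$. Let $V$ be an irreducible representation of $\GG_1$. It remains irreducible for $\KK$, and $\sigma_{V,Y}$ is an intertwiner, so $V^{\Lambda_1}\in\I\tens\B(H_Y)$. Proposition \ref{criterion} now gives $d_V=1$. Hence $\GG_1$ is the dual of a cyclic group, and is coamenable.

In the second case Theorem \ref{general} shows that the index $2$ is full as well. Both restriction functors are then equivalences onto $\Rep\KK$. By \eqref{hex}, the maps $\sigma_{V,W}$ define a unitary braiding on $\Rep\KK\simeq\Rep\GG_1$. So $\GG_1$ is coamenable by Theorem \ref{known}\eqref{kL}. Both cases contradict our assumptions.
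\end{proof}

\begin{corollary}\label{pairs}
Let $\sM_1,\sM_2\subset\sM$ be complementary subalgebras of dimension at least $5$. Every proper closed quantum subgroup of $\Aut(\sM;\sM_1,\sM_2)$ is finite if and only if $\beta_i$ generates $\Aut(\sM_i,\tau)$ for $i=1,2$.
\end{corollary}

\begin{proof}
Sufficiency follows from Theorem \ref{NST} and Theorem \ref{known}\eqref{kB}. Suppose that $\beta_1$, say, generates a proper quantum subgroup $\KK_1$. Then $\sigma$ is also a pairing between $\KK_1$ and $\Aut(\sM_2,\tau)$, and its double is an infinite proper closed quantum subgroup.
\end{proof}

\section{Quantum groups generated by pinwheel families}

In this section we construct pairs to which Corollary \ref{pairs} applies. A direct sum of families can make one Hopf image large, but it makes the other one proper. We avoid this by using a pinwheel tiling, as in the product bases of \cite{Be}.

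A unitary $U\in M_n(\CC)\tens M_k(\CC)$ is a \emph{biunitary} if its partial transpose is unitary. Equivalently, $U=u^\pi$ for a representation $\pi$ of $\C(U_n^+)$. This property is stable under the adjoint and under the flip. By \eqref{Kac}, a biunitary gives a complementary pair
\begin{equation}\label{vertex}
\sM_1=M_n(\CC)\tens\I,\qquad\sM_2=U\bigl(\I\tens M_k(\CC)\bigr)U^*\qquad\text{in}\quad\sM=M_{nk}(\CC).
\end{equation}

Let $E=\CC^l$ with $l\geq3$. For $g_1,g_2\in U(E)$ and $v_1,v_2\in U(2)$, consider the biunitary
\begin{equation}\label{tile}
g_1\oplus g_2\oplus\diag(v_1,v_2,\I,\dotsc,\I)\qquad\text{on}\quad E\tens\CC^4=E\oplus E\oplus(E\tens\CC^2).
\end{equation}
Fix $n,k\geq9$, and split $\CC^n=E_1\oplus E_2\oplus E_3$ and $\CC^k=F_1\oplus F_2\oplus F_3$ into coordinate subspaces, with $E_1,E_3,F_1,F_3$ of dimension $4$. Write $E_{12}=E_1\oplus E_2$, and so on. Then $\CC^n\tens\CC^k$ is the orthogonal sum of the five \emph{tiles}
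\[
E_{12}\tens F_1,\qquad E_{23}\tens F_3,\qquad E_3\tens F_{12},\qquad E_1\tens F_{23},\qquad E_2\tens F_2.
\]

\begin{definition}
A \emph{pinwheel} is a unitary on $\CC^n\tens\CC^k$ which has the form \eqref{tile} on each of the first two tiles, the flipped form \eqref{tile} on each of the next two, and is the identity on the last one.
\end{definition}

The parameters on different tiles are independent. Together they form a point $\omega$ of a connected compact Lie group $\Omega$, which we equip with Haar measure. The pinwheel $U_\omega$ is a biunitary, since the partial transpose is computed tile by tile.

The construction is symmetric. After interchanging the labels $E_1$ and $E_3$, the operator $\Sigma U_\omega^*\Sigma$ is a pinwheel for $(k,n)$, and its pair \eqref{vertex} is isomorphic to $(\sM_2,\sM_1)$. This change of parameters preserves Haar measure.

\begin{proposition}\label{generic}
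For almost every $\omega\in\Omega$, the families $\beta_1$ and $\beta_2$ associated with $U_\omega$ generate $\Aut(\sM_1,\tau)$ and $\Aut(\sM_2,\tau)$.
\end{proposition}

\begin{proof}
By symmetry it is enough to consider $\beta_1$. Identify $\sM_2$ with $M_k(\CC)$ through \eqref{vertex}. For each $a$, the $\Lambda_1$-fixed vectors of $X^{\tens a}$ form the kernel of a matrix which depends real-analytically on $\omega$. This kernel always contains the $\Aut(\sM_1,\tau)$-invariant vectors. If the two spaces agree for one $\omega$, they agree outside the zero set of a non-zero analytic function, and hence almost everywhere. By Proposition \ref{criterion}, it is therefore enough to find one $\omega$ for which $\beta_1$ is generating.

Let $U=U_\omega$ be the identity on the last three tiles. On the first two tiles, choose the pairs $g_1,g_2$ to generate dense subgroups of $U(E_{12})$ and $U(E_{23})$ respectively, and choose $v_1,v_2$ to be free generators of a free group. Let $\pi$ be the representation of $\C(U_n^+)$ with $u^\pi=U^*$. It has as direct summands the evaluations at the four matrices $g_i^*\oplus\I$, and the representation given by $\diag(v_1^*,v_2^*,\I,\dotsc,\I)$. Since $E_2\neq0$, the groups $U(E_{12})$ and $U(E_{23})$ generate $U(n)$. So the Hopf image of $\pi$ contains $U(n)$, and it contains $\widehat{\mathbb{F}_2}$ in a $2\times2$ corner. By Theorem \ref{known}\eqref{kC} it contains successively $U_2^+,U_3^+,\dotsc,U_n^+$. By Theorem \ref{known}\eqref{kB} and Proposition \ref{criterion}, the family
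\[
a_j\longmapsto U^*(a_j\tens\I)U=\sum_ia_i\tens y_{ij}
\]
on $M_n(\CC)$ thus generates $\Aut(\sM_1,\tau)$.

It remains to see that this family is a direct summand of $\beta_1$. Fix a unit vector $\zeta_0\in F_2$. As $U$ is the identity on $\CC^n\tens\zeta_0$, the elements $b_\zeta=U(\I\tens|\zeta\ra\la\zeta_0|)$ with $\zeta\in\CC^k$ belong to $\sM_2$. They satisfy
\[
(a_j\tens\I)\,b_\zeta=\sum_ib_{y_{ij}\zeta}\,(a_i\tens\I).
\]
Comparison with \eqref{beta} ends the proof.
\end{proof}

\section{Quantum groups generated by every non-trivial family}

We now show that a generic pinwheel has no finite quantum symmetry. The main point is that a finite family can follow a deformation of the pair only if it fixes the direction of the deformation. Deformations of commuting squares of the kind used below appear in \cite{Ni}. Primes denote relative commutants.

\begin{proposition}\label{rigid}
Let $\sM_1,\sM_2\subset\sM$ be complementary, and let $h=h^*\in\sM$ be orthogonal to $\sM_1$, $\sM_2$, $\sM_1'$ and $\sM_2'$. Let $\sB=M_d(\CC)$, and let $\beta^t\colon\sM\to\sM\tens\sB$ be a differentiable path of quantum families, defined for $t$ near $0$, such that $\beta^t$ leaves $\sM_1$ and $e^{ith}\sM_2e^{-ith}$ invariant. Then $\beta^0(h)=h\tens\I$.
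\end{proposition}

\begin{proof}
Put $\beta=\beta^0$ and $z=\beta(h)-h\tens\I$. The derivative of $\beta^t$ at $0$ is a derivation from $\sM$ to $\sM\tens\sB$, viewed as a bimodule through $\beta$. Derivations of a semisimple algebra are inner, so it equals $[y,\beta(\cdot)]$ for some $y\in\sM\tens\sB$. Its restriction to $\sM_1$ takes values in $\sM_1\tens\sB$, and so is also implemented by an element of that algebra. Thus $y\in\sM_1\tens\sB+\beta(\sM_1)'$. The homomorphisms
\[
x\longmapsto(e^{-ith}\tens\I)\,\beta^t(e^{ith}xe^{-ith})\,(e^{ith}\tens\I)
\]
map $\sM_2$ into $\sM_2\tens\sB$, and their derivative is implemented by $y+iz$. So in the same way $y+iz\in\sM_2\tens\sB+\beta(\sM_2)'$. Therefore
\[
z\in\sM_1\tens\sB+\sM_2\tens\sB+\beta(\sM_1)'+\beta(\sM_2)'.
\]
We show that $z$ is orthogonal to these four spaces with respect to $\tau\tens\tr$, so that $z=0$.

For $\sM_j\tens\sB$ this follows from Proposition \ref{universal}\eqref{u1}. Let $(x_i)$ be a self-adjoint orthonormal basis of $\sM_j$, and let $(u_{li})$ be the matrix of the restriction of $\beta$ to $\sM_j$. As the trace is canonical, $\sum x_i^2=(\dim\sM_j)\I$, and $\Theta(x)=\sum_ix_ixx_i$ is $\dim\sM_j$ times the orthogonal projection of $x$ onto $\sM_j'$. Hence $\Theta(h)=0$. Since $\sum_iu_{li}u_{l'i}=\delta_{ll'}\I$, we get
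\[
\sum_i\beta(x_i)\,z\,\beta(x_i)=\beta\bigl(\Theta(h)\bigr)-\Theta(h)\tens\I=0.
\]
Multiplying by an element of $\beta(\sM_j)'$ and taking the trace shows that $z\perp\beta(\sM_j)'$.
\end{proof}

\begin{proposition}\label{nofinite}
For almost every $\omega\in\Omega$, every finite quantum family preserving the pair associated with $U_\omega$ is trivial.
\end{proposition}

\begin{proof}
Fix $d\geq1$. Consider the set of all $(\omega,\beta)$ such that $\beta\colon\sM\to\sM\tens M_d(\CC)$ is a non-trivial quantum family preserving the pair of $U_\omega$. This set is semialgebraic, and so is its projection $\Omega_d\subset\Omega$. It suffices to prove that $\Omega_d$ is null.

If it is not null, it has non-empty interior. A semialgebraic surjection has a semialgebraic section, and a semialgebraic map is continuously differentiable outside a set of smaller dimension (\cite[Chapters 6 and 7]{vdD}). So on some non-empty open set $O\subset\Omega$ we have a continuously differentiable choice $\omega\mapsto\beta_\omega$ of such families.

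Let $g_1,g_2$ be the parameters of the first tile, and let $(\xi_i)$ be an orthonormal eigenbasis of $g_1g_2^*$ in $E_{12}$. Let $(\eta_j)$ be the analogous basis of $E_{23}$, coming from the second tile. These are eigenbases of independent Haar unitaries, and $E_{12}\cap E_{23}\neq0$. So for almost every $\omega$ we have $\la\xi_i|\eta_j\ra\neq0$ for all $i,j$. Fix such an $\omega\in O$, and write $U=U_\omega$ and $\beta=\beta_\omega$.

Let $a_0$ be a non-zero traceless self-adjoint operator on $E_{12}$, diagonal in the basis $(\xi_i)$. Let $b_0=\diag(1,-1,0,0)$ on $F_1$. Extend both by zero, and put
\[
h=a_0\tens b_0,\qquad a=a_0\tens\I\in\sM_1,\qquad b=U(\I\tens b_0)U^*\in\sM_2.
\]
The operator $\I\tens b_0$ is supported on the first and third tiles and preserves each of them. It commutes with $U$ on the first tile, and $a$ vanishes on the third. Hence $h=ab$.

Since $a_0$ commutes with $g_1g_2^*$, we have $U^*hU=g_1^*a_0g_1\tens b_0$. So both $h$ and $U^*hU$ are tensor products of traceless matrices. This shows that $h$ is orthogonal to $\sM_1$, $\sM_1'$, $\sM_2$ and $\sM_2'$. Finally, $e^{ith}U$ is the pinwheel obtained by replacing $g_1,g_2$ with $e^{ita_0}g_1,e^{-ita_0}g_2$. Proposition \ref{rigid} therefore applies, and gives
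\begin{equation}\label{fixed}
\beta(a)\beta(b)=ab\tens\I.
\end{equation}

Choose self-adjoint orthonormal bases of $\sM_1$ and $\sM_2$ which begin with multiples of $a$ and $b$. Let $(x_i)$ and $(y_j)$ be the first columns of the matrices of the two restrictions of $\beta$. By \eqref{fixed} we have $x_iy_j=\delta_{i1}\delta_{j1}\I$. So $x_1$ and $y_1$ are invertible, and the other entries vanish. Thus $\beta(a)=a\tens g$ and $\beta(b)=b\tens g$ for a self-adjoint unitary $g$. The second formula shows that $g$ does not depend on $a_0$. We may choose $a_0$ with $\tau(a^3)\neq0$, and then invariance of $\tau$ gives $g^3=\I$. Hence $g=\I$.

It follows that $\beta$ fixes all the elements $a$ as above, and so the algebra they generate. This algebra contains the projections $|\xi_i\ra\la\xi_i|\tens\I$. The second tile shows in the same way that $\beta$ fixes the projections $|\eta_j\ra\la\eta_j|\tens\I$. Since all $\la\xi_i|\eta_j\ra$ are non-zero, these projections together generate $\sM_1$. So $\beta_\omega$ is trivial on $\sM_1$ for almost every $\omega\in O$. By symmetry the same holds for $\sM_2$. Thus $\beta_\omega$ is trivial for almost every $\omega\in O$, a contradiction.
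\end{proof}

\begin{theorem}\label{main}
Let $n,k\geq9$. For $\omega\in\Omega$, let $\GG_\omega=\Aut(\sM;\sM_1,\sM_2)$ be associated with the pinwheel $U_\omega$. Then for almost every $\omega$:
\begin{enumerate}
\item\label{m1} $\GG_\omega$ is of Kac type, has the fusion rules of $SO(3)\times SO(3)$, and acts faithfully and ergodically on $M_{nk}(\CC)$, and $\Pol(\GG_\omega)$ is finitely presented;
\item\label{m2} every finite dimensional unital $*$-representation of $\C(\GG_\omega)$ is a multiple of the counit;
\item\label{m3} the only closed quantum subgroups of $\GG_\omega$ are the trivial group and $\GG_\omega$;
\item\label{m4} every non-trivial quantum family preserving the pair generates $\GG_\omega$.
\end{enumerate}
The quantum groups $\GG_\omega$ with these properties fall into continuum many isomorphism classes.
\end{theorem}

\begin{proof}
Let $\omega$ satisfy the conclusions of Propositions \ref{generic} and \ref{nofinite}.

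Ad \eqref{m1}. The double is monoidally equivalent to $\Aut(\sM_1,\tau)\times\Aut(\sM_2,\tau)$, so Theorem \ref{known}\eqref{kB} gives the fusion rules. The representation $X\tens Y$ on $L^2(\sM)$ is generating and contains the trivial representation once. A finite presentation consists of Wang's relations for the two factors together with \eqref{rel}.

Ad \eqref{m2}. This is Proposition \ref{nofinite}, combined with Proposition \ref{universal}\eqref{u2}.

Ad \eqref{m3}. A proper closed quantum subgroup $\KK$ is finite by Corollary \ref{pairs}. Then $\C(\KK)$ is a finite dimensional quotient of $\C(\GG_\omega)$, and so $\C(\KK)=\CC$ by \eqref{m2}.

Ad \eqref{m4}. The Hopf image of a non-trivial family is a non-trivial closed quantum subgroup.

For the last claim, write $e_\sN$ for the orthogonal projection of $L^2(\sM)$ onto a subalgebra $\sN$, and put
\[
\nu(\omega)=\Tr(e_{\sM_1'}e_{\sM_2})+\Tr(e_{\sM_2'}e_{\sM_1}).
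\]
By Proposition \ref{remember} below, $\nu(\omega)$ depends only on the isomorphism class of $\GG_\omega$. The function $\nu$ is real-analytic, and it equals $n^2+k^2$ exactly when $\sM_1$ and $\sM_2$ commute. This happens for $U_\omega=\I$, and does not happen when $\beta_1$ is non-trivial. So $\nu$ is not constant, and its level sets are null. The image under $\nu$ of a conull Borel set is therefore an uncountable analytic set, and has the cardinality of the continuum.
\end{proof}

\begin{remark}
\noindent
\begin{enumerate}
\item By Proposition \ref{generic}, both factors $\Aut(\sM_i,\tau)$ are generated by finite families, and hence so is their product. Thus a monoidal equivalence can turn a quantum group generated by a finite family into one which contains no non-trivial finite family.
\item The quantum groups $\GG_\omega$ are not coamenable, but all their group dual subgroups are trivial. So the maximal tori of \cite{BP} need not detect coamenability, even when the fusion rules are those of a compact Lie group.
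\item In the terminology of \cite{Wa2}, the $\GG_\omega$ are simple and almost classical, although their fusion rules are those of a non-simple group. They have property FD, since all their quantum subgroups are normal. They do not have property F, since $\Aut(\sM_1,\tau)$ is a quotient of $\GG_\omega$ which does not come from a normal quantum subgroup. Compare \cite[Section 5]{Wa2}.
\end{enumerate}
\end{remark}

\section{Hadamard matrices and related problems}

A complex Hadamard matrix $H$ of order $N$ gives a complementary pair in $M_N(\CC)$, formed by the diagonal algebra and its conjugate by $H/\sqrt N$. The families $\beta_1$ and $\beta_2$ are then the magic unitaries attached to the rows and to the columns of $H$ (cf.~\cite{BN}). The double is a quantum permutation group on $2N$ points. For $N\geq5$, Corollary \ref{pairs} says that it has no infinite proper closed quantum subgroup exactly when both magic unitaries generate $S_N^+$. This links the Hopf images of a Hadamard matrix with its quantum symmetries, studied in \cite{Gr,BGHP}.

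\begin{question}
Is there a complex Hadamard matrix whose double has no non-trivial proper closed quantum subgroup? Can an example as in Theorem \ref{main} be given explicitly, with algebraic entries?
\end{question}

The proof of Connes embeddability in \cite{BCV} proceeds by generation from proper quantum subgroups. Neither this method nor residual finite dimensionality is available for $\GG_\omega$.

\begin{question}
Is $L^\infty(\GG_\omega)$ Connes embeddable? Are the counit and the Haar state the only extremal tracial states on $\C(\GG_\omega)$?
\end{question}

\section*{Appendix: Recovering a pair from its quantum group}

\renewcommand{\thesection}{A}
\setcounter{proposition}{0}
\setcounter{equation}{0}

Here we prove the statement used to count isomorphism classes in Theorem \ref{main}.

\begin{proposition}\label{remember}
Let $\sM_1,\sM_2\subset\sM$ and $\sN_1,\sN_2\subset\sN$ be complementary pairs of subalgebras of dimension at least $5$. If $\Aut(\sM;\sM_1,\sM_2)\cong\Aut(\sN;\sN_1,\sN_2)$, then some $*$-isomorphism $\sM\to\sN$ carries $\{\sM_1,\sM_2\}$ onto $\{\sN_1,\sN_2\}$.
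\end{proposition}

\begin{proof}
Identify the two quantum groups. The representations $V_i=L^2(\sM_i)\ominus\CC\I$ are the only irreducible ones whose tensor square has exactly three irreducible summands. So, after possibly interchanging $\sN_1$ and $\sN_2$, there are unitary intertwiners $\theta_i\colon L^2(\sM_i)\to L^2(\sN_i)$ with $\theta_i(\I)=\I$. An invariant real structure on an irreducible representation is unique up to a phase. We may therefore rescale $\theta_i$ on $V_i$ so that it preserves the involution. It then preserves the bilinear form $\tau(xy)$.

For $x,y\in V_i$ we have $xy=\tau(xy)\I+\mu_i(x\tens y)$. Here $\mu_i$ spans $\Mor(V_i\tens V_i,V_i)$, and $\mu_i\mu_i^*=(\dim\sM_i-2)\I$ because the trace is canonical. The corresponding map for $\sN_i$, transported by $\theta_i$, is thus $c\mu_i$ with $|c|=1$. Compatibility with the involution forces $c=\pm1$. After changing the sign of $\theta_i$ on $V_i$ if necessary, $\theta_i$ is a $*$-isomorphism.

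Under these identifications the two pairings agree on the vectors $\I\tens b$ and $a\tens\I$. On the irreducible representation $V_1\tens V_2$ they differ by a scalar $\lambda$ of modulus one. Naturality with respect to $\mu_1$, together with \eqref{hex}, gives $\lambda^2=\lambda$. So the pairings coincide, and $ab\mapsto\theta_1(a)\theta_2(b)$ is the required $*$-isomorphism.
\end{proof}

\end{document}
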